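\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{{\mathbb S^2}}
\newcommand{\Hn}{\mathcal H_n}
\newcommand{\en}{\mathfrak e}
\newcommand{\dv}{\mathfrak d}
\newcommand{\Rem}{\mathcal R}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Spherical harmonics with the shortest nodal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

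\begin{abstract}
\textsc{Gichev} suggested that the zonal harmonic has the shortest nodal set among all spherical harmonics of degree $n$ on the two-dimensional sphere.
We prove this up to an additive error $O(1/n)$, that is, up to a bounded number of wavelengths.
In particular, the least nodal length equals $4n+2+\frac{\log n}{2n}+O(1/n)$.
We also describe the harmonics which are optimal to this precision.
They saturate the sup-norm bound and, after a rotation, differ asymptotically from the zonal harmonic only by a phase depending on the longitude.
Hence their quantum limit is that of the zonal harmonics.
The proof bounds the excess of length from below by a weighted energy of the direction field of the gradient flow, and combines an averaging along the flow lines with a quartic inequality which forces the amplitude to focus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

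Let $\Sp\subset\R^3$ be the unit sphere, with colatitude $\theta$ and longitude $\varphi$.
For $n\ge1$, let $\Hn$ be the space of real spherical harmonics of degree $n$, that is, of solutions of
\[
-\Delta u=\la u\quad\text{on }\Sp,\qquad \la=n(n+1).
\]
For $u\in\Hn\setminus\{0\}$ we denote by $L(u)$ the length of the nodal set $Z=\{u=0\}$.
We study the least value of $L$ on $\Hn$ and the harmonics which attain it.

The natural candidate is the \textit{zonal} harmonic $P_n=P_n(\cos\theta)$ given by the Legendre polynomial. Its nodal set consists of $n$ parallels.
We measure the proximity of $u$ to the rotations of $P_n$ by
\[
\kappa(u)=\sqrt{\frac{4\pi}{2n+1}}\,\frac{\|u\|_\infty}{\|u\|_2}\in\big[(2n+1)^{-1/2},1\big].
\]
By the reproducing formula, $\kappa(u)$ is the cosine of the smallest angle in $L^2(\Sp)$ between $u$ and a rotation of $\pm P_n$.

The length of nodal sets on surfaces was bounded from below by a multiple of $\sqrt\la$ by \textsc{Br\"uning} \cite{Br}.
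\textsc{Donnelly \& Fefferman} \cite{DF} proved two-sided bounds of this order on analytic manifolds of any dimension.
Using interior parallels in the nodal domains, \textsc{Savo} \cite{Sa} obtained the explicit lower bound $\frac1{11}\mathrm{Area}\cdot\sqrt\la$ for closed surfaces of nonnegative curvature.
We refer to \textsc{B\'erard \& Helffer} \cite{BH} for an extension of his method, and to \textsc{Han, Murray, \& Tran} \cite{HMT} for sharp bounds in the disk.

For the sphere, \textsc{Gichev} \cite[Section~3]{Gi} proved by integral geometry that
\begin{equation}\label{eq:gichev}
\frac{2\pi}{j_0}\Big(n+\frac12\Big)<L(u)\le 2\pi n,
\end{equation}
where $j_0$ is the first zero of the Bessel function $J_0$, so that $2\pi/j_0\approx2.61$.
The upper bound is attained by $\mathrm{Re}\,(x_1+ix_2)^n$.
As for the lower one, he suggested that its sharp form could be
\begin{equation}\label{eq:conj}
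L(u)\ge L(P_n)\quad\text{for all }u\in\Hn\setminus\{0\}.
\end{equation}
Here $L(P_n)\sim4n$, while the mean nodal length of a random harmonic is $\pi\sqrt{2\la}\approx 4.44\,n$, see \cite{Be}.
To the best of our knowledge, \eqref{eq:gichev} is the best published lower bound for large $n$.

\subsection{Main results}

Our first result establishes \eqref{eq:conj} with an error which tends to zero.

\begin{theorem}[Least nodal length]\label{thm:main}
There is an absolute constant $C$ such that
\begin{equation}\label{eq:main}
L(u)\ge L(P_n)+\frac1{2n}\log\frac1{\kappa(u)}-\frac Cn
\end{equation}
for all $n\ge1$ and $u\in\Hn\setminus\{0\}$. In particular,
\[
\min_{u\in\Hn\setminus\{0\}}L(u)=4n+2+\frac{\log n}{2n}+O\Big(\frac1n\Big).
\]
\end{theorem}

The second result describes the minimizers.
Let $Y_n^m=y_{n,|m|}(\theta)e^{im\varphi}$, $|m|\le n$, be the standard orthonormal harmonics, with signs chosen so that $y_{n,|m|}(\theta)>0$ for small $\theta>0$.
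To $u=\sum_m\hat u_mY_n^m$ we associate its \textit{symbol}
\[
g_u(\varphi)=\sum_{|m|\le n}(-i)^{|m|}\,\hat u_m\,e^{im\varphi}.
\]
The normalized zonal harmonic $Y_n^0$ has the symbol $1$.

\begin{theorem}[Shape of the minimizers]\label{thm:shape}
Let $u_n\in\Hn$ satisfy $\|u_n\|_2=1$ and $L(u_n)\le L(P_n)+C_0/n$ for a fixed $C_0$ and a sequence of degrees $n\to\infty$.
Rotate $u_n$ so that $|u_n|$ is maximal at the north pole.
Then the symbols $g_{u_n}$ are relatively compact in $L^2(0,2\pi)$, and each subsequential limit $g$ satisfies $|g|=1$ almost everywhere.
Consequently,
\begin{equation}\label{eq:qlimit}
u_n^2\,dA\to\frac{d\theta\,d\varphi}{2\pi^2}\quad\text{weakly as measures}.
\end{equation}
\end{theorem}

\begin{remark}
We do not prove \eqref{eq:conj} itself, and it remains open.
A nodal set is of the order of $n^2$ wavelengths long, and Theorem~\ref{thm:main} says that no harmonic can be shorter than $P_n$ by more than a bounded number of them.
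\end{remark}

Let us outline the proof.
An integral identity bounds $L(u)-4\sqrt\la$ from below in terms of an energy $E\ge0$, which is a weighted Dirichlet integral of the direction of $\nabla u$.
This identity is an elementary variant of the closed Kac-Rice formulas of \textsc{Angst \& Poly} \cite{AP} and \textsc{Jubin} \cite{Ju}.
The main task is to show that $E\ge\frac\pi2\log n-C$.
Such a bound resembles the energy of Ginzburg-Landau vortices \cite{BBH}, but it does not follow from a degree count: the weight vanishes at the zeros and at the critical points of $u$, and a line field on $\Sp$ can halve its energy by using four defects of degree $1/2$.

We work instead with the amplitude $\rho=(u^2+|\nabla u|^2/\la)^{1/2}$.
This function was used in nodal geometry by \textsc{Dong} \cite{Do}, and recently by \textsc{Gu \& Yau} \cite{GY} in the study of critical points.
On the one hand, an averaging along the flow lines shows that $E$ controls $\log\rho$, with the optimal constant.
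On the other hand, a quartic inequality shows that $\int|\nabla\rho^2|^2$ is large compared with the geometric mean of $\rho^4$.
It reflects the fact that any two great circles meet, and is similar in spirit to the bilinear identity of \textsc{Ozawa \& Tsutsumi} \cite{OT}.
If $E$ is small, this is possible only when $\rho$ has a peak as high as that of $P_n$, and the two antipodal peaks cost $\frac\pi2\log n$.

Section~\ref{sec:aux} collects basic facts on spherical harmonics.
The energy and the averaging are treated in Section~\ref{sec:flow}, and the quartic inequality in Section~\ref{sec:ampl}.
Both theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} lists some remaining questions.

\section{Auxiliary facts for spherical harmonics}\label{sec:aux}

We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$.
Constants are absolute unless a dependence is indicated.
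We begin with the zonal harmonic.

\begin{lemma}\label{lem:zonal}
$L(P_n)=4n+2+\frac{\log n}{2n}+O(1/n)$.
\end{lemma}
\begin{proof}
Put $\nu=n+\frac12$, and let $\theta_1<\dots<\theta_n$ be the zeros of $P_n(\cos\theta)$.
Bernstein's inequality gives $\theta_1\ge1/n$.
The function $y=\sqrt{\sin\theta}\,P_n(\cos\theta)$ solves $y''+Q^2y=0$ with $Q^2=\nu^2+1/(4\sin^2\theta)$.
For $1/n\le\theta\le\pi/2$, its phase $\omega$, defined by $\tan\omega=Qy/y'$, satisfies
\[
\omega'=Q+\frac{Q'}{Q}\sin\omega\cos\omega=\nu+\frac1{8\nu\sin^2\theta}+O(\nu^{-2}\theta^{-3}).
\]
By parity, $\omega(\pi/2)-\omega(\theta_j)=(\frac{n+1}2-j)\pi$ for $j\le\frac{n+1}2$. Hence
\[
\nu\theta_j=\Big(j-\frac14\Big)\pi+\frac{\cot\theta_j}{8\nu}+O\big((\nu\theta_j)^{-2}\big).
\]
Thus $\nu\theta_j\asymp j$, and $\theta_j=t_j+\cot t_j/(8\nu^2)+O(\nu^{-1}j^{-2})$ with $t_j=(j-\frac14)\pi/\nu$.
Both $\theta_j$ and $t_j$ are symmetric about $\pi/2$, and $\sum_{j=1}^n\sin t_j=1/(2\sin\frac\pi{4\nu})$. Therefore,
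\[
L(P_n)=2\pi\sum_{j=1}^n\sin\theta_j
=4\nu+\frac\pi{2\nu^2}\sum_{j\le n/2}\frac{\cos^2t_j}{\sin t_j}+O\Big(\frac1n\Big)
=4\nu+\frac{\log n}{2\nu}+O\Big(\frac1n\Big).\qedhere
\]
\end{proof}

We call $u\in\Hn$ \textit{generic} if it is a Morse function and $0$ is its regular value.

\begin{lemma}\label{lem:generic}
Generic harmonics are dense in $\Hn$, and $L$ is continuous on $\Hn\setminus\{0\}$.
\end{lemma}
\begin{proof}
For every $x$, the maps $u\mapsto u(x)$ and $u\mapsto\nabla u(x)$ are surjective, so the density follows from parametric transversality.
The nodal set of any $u\ne0$ consists of smooth arcs and finitely many singular points \cite{Ch}.
Hence $u$ has only simple zeros on almost every great circle.
On such a circle the number of zeros is stable under small perturbations of $u$, and it is at most $2n$.
The Crofton formula and dominated convergence give the continuity.
\end{proof}

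From now on, $u$ is generic, $n\ge2$, and
\begin{equation}\label{eq:norm}
\|u\|_\infty=1=|u(\text{north pole})|.
\end{equation}
We put $k=\sqrt\la$ and regard $u$ also as a function on the sphere $\Sigma$ of radius $k$.
There $\Delta u+u=0$, and the Gauss curvature is $K=k^{-2}$.
Derivatives, integrals and the disks $B_r(x)$ refer to $\Sigma$, unless $\Sp$ is indicated.
The norm $\|\cdot\|_2$ and the product $\langle\cdot,\cdot\rangle$ always refer to $L^2(\Sp)$.
We set
\[
\rho=\sqrt{u^2+|\nabla u|^2}>0,\qquad v=\log\rho,\qquad
\mu=n\|u\|_2^2=\frac{4\pi n}{2n+1}\,\kappa(u)^{-2}>4,
\]
and denote the mean value of $v$ by $\bar v$.
Finally, $\Omega_1,\Omega_2,\Omega_3$ are the infinitesimal rotations about the coordinate axes.
They are skew-symmetric and preserve $\Hn$, where $\sum\Omega_i^2=-\la$.
Moreover, $\sum(\Omega_if)^2=\la|\nabla f|^2$ for every smooth $f$.

\begin{lemma}\label{lem:basic}
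Under the normalization \eqref{eq:norm}, we have:
\begin{enumerate}[label={\rm(\roman*)}]
\item\label{basic:1} $\rho\le1$, and the derivatives of $u$ of each order are bounded uniformly in $n$.
\item\label{basic:2} $\int_{B_r(x)}\rho^2\lesssim\mu\,r^{3/2}$ for all $x\in\Sigma$ and $r>0$.
\item\label{basic:3} Along each great circle through the poles,
$\displaystyle\int_{-\pi}^{\pi}\log|u|\,\frac{n\,d\theta}{1+n^2\theta^2}\ge-C$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{basic:1} On a great circle, $u$ is a trigonometric polynomial $t(\theta)$ of degree at most $n$.
The Bernstein-Szeg\H o inequality $t'^2+n^2t^2\le n^2$ gives $\rho\le1$.
The second claim follows from interior elliptic estimates.

\ref{basic:2} By \cite[Theorem~7.3.3]{Sz}, the kernel $\frac{2n+1}{4\pi}P_n(x\cdot y)$ of the projection onto $\Hn$ is bounded by $C\sqrt n\,(1-(x\cdot y)^2)^{-1/4}$.
The Schur test shows that a cap of radius $\tau$ in $\Sp$ carries at most the fraction $C\sqrt n\,\tau^{3/2}$ of $\|a\|_2^2$, for any $a\in\Hn$.
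We apply this with $\tau=r/k$ to $u$ and to $\Omega_iu/k$, and multiply by $k^2$.

\ref{basic:3} We have $|t(\theta)|=|p(e^{i\theta})|$ for a polynomial $p$ of degree at most $2n$.
In the unit disk $|p|\le1=|p(1)|$ and $|p'|\le2n$, so $|p(z_0)|\ge\frac12$ at $z_0=1-\frac1{4n}$.
The Poisson kernel at $z_0$ is comparable to $n/(1+n^2\theta^2)$, and $\log|p|\le0$ is subharmonic. This gives the claim.
\end{proof}

\section{Gradient flow and the excess of length}\label{sec:flow}

\subsection{The energy}

Away from $Z$ and the critical points, we define the unit vector $N$ and the phase $\al\in(0,\pi/2)$ by
\[
N=-\frac{\nabla|u|}{|\nabla u|},\qquad |u|=\rho\cos\al,\qquad|\nabla u|=\rho\sin\al.
\]
We abbreviate $s=\sin\al$ and $c=\cos\al$.
Let $T$ be the rotation of $N$ by $\pi/2$, and write $\nabla_TN=HT$ and $\nabla_NN=\beta T$.
Thus $H=\Div N$ is the curvature of the level lines, and $\beta$ is that of the flow lines.
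Subscripts $N$ and $T$ denote components of vectors and directional derivatives of functions.

The equation for $u$ gives $|\nabla u|_N=|u|-H|\nabla u|$, and the symmetry of the Hessian gives $|\nabla u|_T=\beta|\nabla u|$. Hence
\begin{equation}\label{eq:frame}
\al_N=1-scH,\qquad\al_T=sc\beta,\qquad v_N=-s^2H,\qquad v_T=s^2\beta.
\end{equation}
We shall use the fields $V=HN-\beta T$ and $W=\beta N+HT$, for which $|V|=|W|=|\nabla N|$. They satisfy
\begin{equation}\label{eq:VW}
\Div V=-K,\qquad\Div(s^2W)=0,\qquad\nabla\al\cdot V=H-sc|V|^2,\qquad\nabla\al\cdot W=\beta.
\end{equation}
Indeed, the first relation is the structure equation of the frame $(N,T)$.
The second holds since $s^2W$ is a rotated gradient of $v$, and the last two follow from \eqref{eq:frame}.
Define
\[
w(\al)=(\al-sc)\,sc\asymp\al^4c,\qquad\en=w|V|^2,\qquad E=\int\en.
\]

\begin{lemma}\label{lem:identity}
$L(u)\ge4k+E/(\pi k)$.
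\end{lemma}
\begin{proof}
Let $G(\al)=(\al^2-s^2)/2\ge0$, so that $G'=\al-sc$.
By \eqref{eq:frame} and \eqref{eq:VW},
\[
\Div(\al N-GV)=1+\en+GK.
\]
We integrate this over each nodal domain.
The field is bounded near the finitely many critical points, so they give no contribution.
On the boundary, $N$ is the outward normal and the flux density is $\pi/2-G(\pi/2)H$.
The values of $H$ on the two sides of $Z$ are opposite, and the length of $Z$ in $\Sigma$ is $kL(u)$.
Summing up, we get $\pi kL(u)=4\pi k^2+E+\int GK$.
\end{proof}

\subsection{Averaging along the flow lines}

Let $100\le r_0\le k$.
Given a line through the center of $\Sigma$, let $\varrho$ be the Euclidean distance to it, and put
\begin{equation}\label{eq:h}
h=(r_0^2+\varrho^2)^{-1/2},\qquad\eta=\sqrt h\le\tfrac1{10}.
\end{equation}
Then $|\nabla h|\le h^2$, $K\le2h^2$, and $\int h^{9/4}\lesssim1$.
The constants in this subsection do not depend on $r_0$.
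We first estimate the region where the phase is small.

\begin{lemma}\label{lem:ridge}
$\displaystyle\int_{\{\al<2\eta\}}h^{7/4}\lesssim\int h^{1/4}(\en+h^2)$.
\end{lemma}
\begin{proof}
Let $\Phi=c\min\{\al,2\eta\}$.
The field $h^{7/4}\Phi N$ vanishes on $Z$ and at the critical points, and it is Lipschitz on $\Sigma$.
By \eqref{eq:frame},
\[
\Div(h^{7/4}\Phi N)=h^{7/4}\big(\pa_\al\Phi+(\Phi-sc\,\pa_\al\Phi)H\big)+O(h^{11/4}).
\]
If $\al<2\eta$, then $\pa_\al\Phi\ge\frac12$ and $|(\Phi-sc\,\pa_\al\Phi)H|\lesssim\al^3|V|\lesssim\sqrt\en$.
Elsewhere $\Phi=2\eta c$, so that $|\pa_\al\Phi|\le2\eta$ and $|(\Phi-sc\,\pa_\al\Phi)H|\lesssim\eta c|V|\lesssim\sqrt\en/\eta$.
Since $h^{7/4}(\eta+\sqrt\en/\eta)\lesssim h^{1/4}(\en+h^2)$, integration over $\Sigma$ gives the claim.
\end{proof}

For a vector field $\xi$, we introduce the deviation
\[
\dv_\xi=w\,(H+2\xi_N)^2+w\,(\beta-\xi_T/s^2)^2.
\]
Since $w/s^4$ is bounded, we have
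\begin{equation}\label{eq:ed}
\en\le2\dv_\xi+C|\xi|^2.
\end{equation}
The next result says that, when tested against slowly varying fields, $\en$ behaves like $\frac12|\nabla v|^2$ and $\dv_\xi$ like $\frac12|\nabla v-\xi|^2$.

\begin{proposition}\label{prop:aver}
Let $\xi$ be a Lipschitz vector field on $\Sigma$ such that $|\xi|\le\Lambda h$ and $|\nabla\xi|\le\Lambda h(h+|\nabla v|)$. Then
\[
\left|\int\Big(\nabla v\cdot\xi-\frac12|\xi|^2\Big)-\int(\en-\dv_\xi)\right|\le C(\Lambda)\int h^{1/4}(\en+h^2).
\]
\end{proposition}
\begin{proof}
Constants in this proof depend on $\Lambda$.
By \eqref{eq:frame}, the difference of the integrands is
\begin{align*}
P&:=\nabla v\cdot\xi-\tfrac12|\xi|^2-\en+\dv_\xi\\
&\phantom{:}=(4w-s^2)H\xi_N+\Big(1-\frac{2w}{s^4}\Big)s^2\beta\xi_T+\Big(4w-\frac12\Big)\xi_N^2+\Big(\frac w{s^4}-\frac12\Big)\xi_T^2.
\end{align*}
The four coefficients in parentheses have zero mean over $(0,\pi/2)$.
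More precisely, set
\[
F_1=\int_0^\al(s^2-4w),\qquad
F_2=\int_0^\al\Big(\frac{2w}{s^4}-1\Big)=\al-\frac{\al-sc}{s^2},\qquad
F_3=\int_0^\al\Big(\frac12-4w\Big).
\]
As $\int_0^{\pi/2}w=\pi/16$, all three functions vanish at $\pi/2$.
Thus $|F_1|\lesssim\al^3c$ and $|F_2|+|F_3|\lesssim\al c$.
Also, $|F_1'|\lesssim\al^2$ and $|F_2'|+|F_3'|\lesssim1$.
Consider the corrector
\[
X=F_1\xi_NV+F_2\xi_T\,s^2W+\big(F_3\xi_N^2-\tfrac12F_2\xi_T^2\big)N.
\]
Since $|\nabla v|\le|V|$, we have $|\nabla\xi_N|+|\nabla\xi_T|\lesssim h|V|+h^2$.
Therefore, \eqref{eq:frame} and \eqref{eq:VW} give
\[
\Div X=F_1'H\xi_N+F_2's^2\beta\xi_T+F_3'\xi_N^2-\tfrac12F_2'\xi_T^2+O\big(\al^3c\,h|V|^2+\al c\,h^2|V|+h^3\big).
\]
The main terms add up to $-P$. Recalling that $\en\asymp\al^4c|V|^2$, we obtain
\begin{equation}\label{eq:PX}
|P+\Div X|\lesssim\frac h\al\,(\en+h^2).
\end{equation}

We now cut off the small values of $\al$.
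Let $\chi=\chi_0(\al/\eta)$, where $0\le\chi_0\le1$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$.
The field $\chi X$ vanishes on $Z$ and near the critical points.
Hence it is Lipschitz on $\Sigma$, and \eqref{eq:PX} yields
\[
\Big|\int P\Big|\lesssim\int\eta\,(\en+h^2)+\int_{\{\al<2\eta\}}\big(|P|+|X||\nabla\chi|\big).
\]
On $\{\al<2\eta\}$ we have $\sqrt\en\asymp\al^2|V|$, and so $|P|\lesssim h\sqrt\en+h^2$.
Where $\nabla\chi\neq0$, we have $\al\asymp\eta$, and hence
\[
|X||\nabla\chi|\lesssim\big(\eta^3h|V|+\eta h^2\big)\big(\eta^{-1}+|V|\big)\lesssim h\sqrt\en+h^2+\eta\,(\en+h^2).
\]
Finally, $h\sqrt\en+h^2\lesssim h^{1/4}\en+h^{7/4}$, and Lemma~\ref{lem:ridge} completes the proof.
\end{proof}

\section{Oscillation of the amplitude}\label{sec:ampl}

In this section, we estimate from both sides the Dirichlet integral
\[
D=\int|\nabla f|^2,\qquad f=\rho^2=\Big(2+\frac{\Delta_{\Sp}}{2\la}\Big)u^2.
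\]
Note that a Dirichlet integral has the same value on $\Sigma$ and on $\Sp$.

\subsection{Lower bound}

Let $\mathsf m:\Hn\otimes\Hn\to L^2(\Sp)$ be the multiplication map $a\otimes b\mapsto ab$.
For a tensor $A$, put $f_A=(2+\Delta_{\Sp}/(2\la))\,\mathsf mA$, so that $f=f_{u\otimes u}$.
On $\Hn\otimes\Hn$ we consider the symmetric operators
\[
\mathsf B=\frac1\la\sum_{i=1}^3\Omega_i\otimes\Omega_i,\qquad\mathsf M=1-\mathsf B^2.
\]

\begin{lemma}\label{lem:quartic}
We have $0\le\mathsf M\le1$, and every symmetric tensor $A$ satisfies
\[
\la\,\langle\mathsf MA,A\rangle^{3/2}\lesssim\|A\|\int|\nabla f_A|^2.
\]
\end{lemma}
\begin{proof}
The space $\Hn\otimes\Hn$ contains each irreducible representation of $SO(3)$ of degree $l=0,\dots,2n$ exactly once, and symmetric tensors correspond to even $l$.
The Casimir operator $2\la(1-\mathsf B)$ equals $l(l+1)$ on the $l$-th component.
Hence $\mathsf M=4x_l(1-x_l)$ there, where $x_l=l(l+1)/(4\la)\in[0,1)$.

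Write $A=\sum A_l$.
By Schur's lemma, $\mathsf mA_l\in\mathcal H_l$ and $\|\mathsf mA_l\|_2^2=\gamma_l\|A_l\|^2$, where $\gamma_l$ is the eigenvalue of $\mathsf m\mathsf m^*$ on $\mathcal H_l$.
The kernel of $\mathsf m\mathsf m^*$ is $\big(\frac{2n+1}{4\pi}P_n(x\cdot y)\big)^2$.
The Funk-Hecke formula and the formula of \textsc{Adams} \cite{Ad} give
\[
\gamma_{2j}=\frac{(2n+1)^2}{8\pi}\int_{-1}^1P_n^2P_{2j}\,dt
=\frac{(2n+1)^2}{4\pi}\,\frac{b_j^2\,b_{n-j}}{(2n+2j+1)\,b_{n+j}},\qquad b_j=4^{-j}\binom{2j}j.
\]
We have $b_j\asymp(j+1)^{-1/2}$ and $\la(1-x_{2j})=(n-j)(n+j+1)+j/2\gtrsim n(n-j+1)$. Therefore,
\[
\gamma_{2j}\gtrsim\Big(\frac n{n-j+1}\Big)^{1/2}\gtrsim(1-x_{2j})^{-1/2}.
\]
It follows that
\[
\int|\nabla f_A|^2=16\la\sum_lx_l(1-x_l)^2\gamma_l\|A_l\|^2\gtrsim\la\sum_l\big(x_l(1-x_l)\big)^{3/2}\|A_l\|^2,
\]
and H\"older's inequality concludes the proof.
\end{proof}

On a product tensor, $\mathsf M$ can be small only if the factors concentrate near a great circle.

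\begin{lemma}\label{lem:circle}
For every $a\in\Hn$ there is a unit vector $\omega\in\R^3$ such that, for all $b\in\Hn$,
\[
\langle\mathsf M(a\otimes b),a\otimes b\rangle\ge\frac{\|b\|_2^2}3\int_{\Sp}(x\cdot\omega)^2\Big(a^2+\frac{|\nabla_{\Sp}a|^2}\la\Big).
\]
\end{lemma}
\begin{proof}
Everything in this proof refers to $\Sp$.
The matrix $\Gamma_a=(\langle\Omega_ia,\Omega_ja\rangle/\la)_{i,j}$ is nonnegative and has trace $\|a\|_2^2$.
We choose coordinates so that $\omega=(0,0,1)$ is an eigenvector for its largest eigenvalue.
Since $|\Omega_3a|^2\le(1-x_3^2)|\nabla a|^2$, the left-hand side equals
\[
\|a\|_2^2\|b\|_2^2-\tr(\Gamma_a\Gamma_b)\ge\|b\|_2^2\Big(\|a\|_2^2-\frac{\|\Omega_3a\|_2^2}\la\Big)\ge\frac{\|b\|_2^2}\la\int x_3^2|\nabla a|^2.
\]
Integrating $x_3^2\,\Delta(a^2)/2$ by parts and using $\Delta x_3^2=2-6x_3^2$, we find
\[
(\la-3)\int x_3^2a^2=\int x_3^2|\nabla a|^2-\|a\|_2^2.
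\]
As $\la\ge6$, this gives $\int x_3^2a^2\le\frac2\la\int x_3^2|\nabla a|^2$, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:mean}
$\exp(2\bar v)\lesssim n^{-1}D^{2/3}\mu^{-1/3}$.
\end{corollary}
\begin{proof}
The mean of $\log(x\cdot\omega)^2$ over $\Sp$ equals $-2$.
Thus Jensen's inequality and Lemmas~\ref{lem:circle} and \ref{lem:quartic}, applied to $A=u\otimes u$, give
\[
\exp(2\bar v)\lesssim\int_{\Sp}(x\cdot\omega)^2f\lesssim\frac{\langle\mathsf MA,A\rangle}{\|u\|_2^2}\lesssim\Big(\frac D\la\Big)^{2/3}\|u\|_2^{-2/3}.
\]
It remains to substitute $\|u\|_2^2=\mu/n$.
\end{proof}

\subsection{Upper bound}

The density $\en$ does not control $|\nabla f|^2$ near $Z$, where the weight $w$ vanishes.
However, this region is thin, and a polynomial cannot concentrate on it.
The argument is of Plancherel-P\'olya type.

\begin{lemma}\label{lem:upper}
For every $\delta\in(0,\frac12)$ and every measurable set $O\subset\Sigma$,
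\begin{equation}\label{eq:upper}
\int_O|\nabla f|^2\lesssim\delta D+\frac1\delta\int_O\rho^2\en.
\end{equation}
In particular, $D\lesssim\int\rho^2\en$.
\end{lemma}
\begin{proof}
Let $S=\{|u|<\delta\rho^3\}$.
Outside $S$ we have $c\ge\delta\rho^2$, and so $|\nabla f|^2=4\rho^4s^4|V|^2\lesssim\rho^2\en/\delta$.
It remains to prove that $\int_S|\nabla f|^2\lesssim\delta D$.

Let $B$ be a disk of radius $1$.
We test the equation with the truncation of $u$ at the levels $\pm\tau$, multiplied by a cutoff function.
As $\rho\le1$, this gives
\[
\int_{B\cap\{|u|<\tau\}}|\nabla u|^2\lesssim\tau.
\]
On $S\cap\{2^{-j-1}<\rho\le2^{-j}\}$ we have $|u|<\delta8^{-j}$ and $|\nabla u|\ge2^{-j-2}$.
Hence this set meets $B$ in area $O(\delta2^{-j})$.
Summing over $j\ge0$, we get $|S\cap B|\lesssim\delta$.

Cover $\Sigma$ by unit disks $B_j$ whose doubles have bounded overlap.
Each function $p=\Omega_if$ is a sum of harmonics of degree at most $2n$, so $\int(\Delta p)^2\le16\int p^2$.
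By interior elliptic estimates,
\[
\int_Sp^2\lesssim\delta\sum_j\sup_{B_j}p^2\lesssim\delta\int\big(p^2+(\Delta p)^2\big)\lesssim\delta\int p^2.
\]
Summation over $i$ proves \eqref{eq:upper}.
The last claim follows by taking $O=\Sigma$ and a small $\delta$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:generic}, it suffices to consider a generic $u$ normalized by \eqref{eq:norm}.
We define $h$ by \eqref{eq:h} with respect to the polar axis, and set
\[
\psi=\frac12\log h,\qquad\Rem=\int\dv_{\nabla\psi}.
\]
We have $|\nabla\psi|\le h$ and $|\nabla^2\psi|\lesssim h^2$, uniformly in $r_0$.
By \eqref{eq:ed}, the error in Proposition~\ref{prop:aver} for $\xi=\nabla\psi$ is at most $Cr_0^{-1/4}\Rem+C$.
We fix $r_0$ as an absolute constant so large that
\begin{equation}\label{eq:basic}
\left|\int\Big(\nabla v\cdot\nabla\psi-\frac12|\nabla\psi|^2\Big)-E+\Rem\right|\le\frac12\Rem+C.
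\end{equation}
We may assume that $k\ge r_0$, since \eqref{eq:main} is trivial for bounded $n$.

Let us estimate the integral in \eqref{eq:basic}.
Put $t=\cos\theta$, $\varepsilon=r_0/k$, and $a^2=1+\varepsilon^2$.
Then $\psi=-\frac14\log(a^2-t^2)+\mathrm{const}$, and hence
\[
\int|\nabla\psi|^2\le\frac\pi2\int_{-1}^1\frac{dt}{a^2-t^2}\le\pi\log n+C,\qquad
-\Delta_{\Sp}\psi=p-\frac12,\quad p=\frac{\varepsilon^2(a^2+t^2)}{2(a^2-t^2)^2}.
\]
For $\theta\le\pi/2$ we have $0\le p\sin\theta\lesssim n/(1+n^2\theta^2)$.
Moreover, $\log|u|\le v\le0$, and $|u|$ is antipodally symmetric.
Lemma~\ref{lem:basic}\ref{basic:3} therefore gives $\int_{\Sp}vp\ge-C$, that is, $\int\nabla v\cdot\nabla\psi\ge-2\pi\bar v-C$.
Combining this with \eqref{eq:basic} and Corollary~\ref{cor:mean}, we obtain
\begin{equation}\label{eq:E1}
E\ge\frac\pi2\log n+\frac12\Rem+\frac\pi3\log\mu-\frac{2\pi}3\log D-C.
\end{equation}

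Next we bound $D$.
Let $r$ be the distance in $\Sigma$ to the nearer pole, so that $h\asymp1/(1+r)$.
Decomposing dyadically in $r$ and using Lemma~\ref{lem:basic}\ref{basic:1},\ref{basic:2}, we get
\begin{equation}\label{eq:dyadic}
\int\rho^2h^2\lesssim\sum_{j\ge0}\min\{1,\mu2^{-j/2}\}\lesssim\log\mu,\qquad
\int_{\{r>R\}}\rho^2h^2\lesssim\frac\mu{\sqrt R}\quad\text{for }R\ge1.
\end{equation}
Lemma~\ref{lem:upper} and \eqref{eq:ed} now yield
\begin{equation}\label{eq:D}
D\lesssim\Rem+\log\mu.
\end{equation}
Thus $\log D\le\log(1+\Rem)+\log\log\mu+C$.
Since $\pi/3>1$, it follows from \eqref{eq:E1} that
\begin{equation}\label{eq:E2}
E\ge\frac\pi2\log n+\frac14\Rem+\log\mu-C.
\end{equation}
By Lemma~\ref{lem:zonal}, $L(P_n)=4k+\frac{\log n}{2k}+O(1/n)$.
Hence Lemma~\ref{lem:identity} and \eqref{eq:E2} give
\begin{equation}\label{eq:final}
L(u)\ge L(P_n)+\frac1{\pi k}\Big(\frac14\Rem+\log\mu-C\Big).
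\end{equation}
As $\log\mu\ge2\log(1/\kappa(u))$ and $\pi k\le4n$, this implies \eqref{eq:main}.
The formula for the minimum follows from Lemma~\ref{lem:zonal}.
\qed

\subsection{Proof of Theorem~\ref{thm:shape}}

We may assume that $u_n$ is generic.
Indeed, by Lemma~\ref{lem:generic}, we can first add a tiny multiple of $P_n$ to make the poles the only maximum points of $|u_n|$, then make a much smaller generic perturbation, and finally rotate slightly and renormalize.
This changes $u_n$ and $L(u_n)$ by as little as we wish.

We apply the notation above to $u=u_n/\|u_n\|_\infty$, and let constants depend on $C_0$.
By \eqref{eq:final} and \eqref{eq:D},
\begin{equation}\label{eq:bounded}
\Rem+\mu+D\lesssim1.
\end{equation}
If $\tilde h$ is the function \eqref{eq:h} for an arbitrary axis, then \eqref{eq:ed} gives
\[
\int\tilde h^{1/4}(\en+\tilde h^2)\lesssim\Rem+\int(h^{9/4}+\tilde h^{9/4})\lesssim1.
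\]
Also, $\en-\dv_\xi$ is at most $\en$, and it vanishes where $\xi=0$.
Hence, for every axis, each field $\xi$ admissible in Proposition~\ref{prop:aver} satisfies
\begin{equation}\label{eq:test}
\int\Big(\nabla v\cdot\xi-\frac12|\xi|^2\Big)\le\int_{\{\xi\ne0\}}\en+C(\Lambda).
\end{equation}

Passing to a subsequence, we assume that $\mu\to\mu_\infty$ and that, for every $m$, the $m$-th coefficient of $u_n$ converges to some $z_m$.
Put $g=\sum(-i)^{|m|}z_me^{im\varphi}\in L^2(0,2\pi)$.
We show that $|g|$ is constant and that $g_{u_n}\to g$ in $L^2$.

\smallskip
\textit{Step 1. The function $|g|$ is constant.}
By the Mehler-Heine formula \cite[Theorem~8.1.1]{Sz}, $\sqrt{2\pi/n}\;y_{n,m}(r/k)\to J_m(r)$.
Together with Lemma~\ref{lem:basic}\ref{basic:1}, this shows that in normal coordinates at the north pole of $\Sigma$,
\[
u\to U=\sqrt{\frac{\mu_\infty}{2\pi}}\sum_mz_mJ_{|m|}(r)e^{im\varphi}\quad\text{in }C^1_{\rm loc}(\R^2).
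\]
We claim that
\begin{equation}\label{eq:far}
\frac1R\int_R^{2R}\!\int_0^{2\pi}\Big|\,r\big(U^2+|\nabla U|^2\big)-\frac{\mu_\infty}{\pi^2}|g|^2\Big|\,d\varphi\,dr\to0\quad\text{as }R\to\infty.
\end{equation}
For finite sums this follows from the asymptotics of the Bessel functions.
It extends to the general case by density, because $U$ is the Fourier transform of an $L^2$-density on the unit circle, and so $\int_{|x|<R}(U^2+|\nabla U|^2)\lesssim R\sum|z_m|^2$, see \cite[Theorem~7.1.26]{Ho}.

Let $\phi(\varphi)$ be a smooth periodic function, $|\tau|\le1$, and $R\ge r_0$.
Let $\zeta$ be a standard radial cutoff which equals $1$ within distance $R$ of the north pole and vanishes beyond distance $2R$.
For large $n$, consider
\[
\xi_1=\tau\zeta h^2\phi\,\pa_\varphi,\qquad\xi=\nabla\psi+\tanh'(v-\psi)\,\xi_1.
\]
Since $|\pa_\varphi|=\varrho\le1/h$, the field $\xi$ is admissible with $\Lambda$ depending only on $\phi$.
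By \eqref{eq:basic} and \eqref{eq:bounded}, we have $\int(\nabla v\cdot\nabla\psi-\frac12|\nabla\psi|^2)\ge E-C$.
Subtracting this from \eqref{eq:test}, we get
\[
\int\nabla\big(\tanh(v-\psi)\big)\cdot\xi_1\le C+\frac12\int|\xi_1|^2\le C+C\tau^2\log R,
\]
where $C$ depends on $\phi$.
Here $\tanh(v-\psi)=\Xi(\rho^2/h)$ with the bounded Lipschitz function $\Xi(t)=\frac{t-1}{t+1}$, $t\ge0$.
Thus the left-hand side equals $-\tau\int\Xi(\rho^2/h)\,\zeta h^2\phi'$.
We let $n\to\infty$, divide by $\log R$, and let $R\to\infty$. By \eqref{eq:far},
\[
-\tau\int_0^{2\pi}\Xi\big(\mu_\infty|g|^2/\pi^2\big)\,\phi'\,d\varphi\le C\tau^2.
\]
As $\tau$ is arbitrary, the integral vanishes for every $\phi$.
Since $\Xi$ is injective, $|g|$ is constant.

\smallskip
\textit{Step 2. The amplitude has no peaks away from the poles.}
Suppose that $\rho(x_1)\ge\delta>0$, and let $r(x_1)=2R\ge2$.
By Lemma~\ref{lem:basic}\ref{basic:1}, $\rho\ge\delta/2$ on a disk about $x_1$ of radius comparable to $\delta$.
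Let $m_1$ and $m_2$ be standard radial bump functions of integral one, supported in this disk and in $B_R(x_1)$, respectively.
Let $\psi_1$ be a radial solution of $-\Delta\psi_1=2\pi(m_1-m_2)$.
The field $\xi=\frac14\nabla\psi_1$ is supported in $B_R(x_1)$, and it is admissible for the axis through $x_1$ with $\Lambda=\Lambda(\delta)$.

Jensen's inequality and Lemma~\ref{lem:basic}\ref{basic:2} give $\int vm_2\le-\frac14\log R+C$. Therefore,
\[
\int\nabla v\cdot\xi\ge\frac\pi8\log R-C(\delta),\qquad\frac12\int|\xi|^2\le\frac\pi{16}\log R+C(\delta).
\]
On the other hand, $h\lesssim1/R$ in $B_R(x_1)$, so $\int_{B_R(x_1)}\en\lesssim1$ by \eqref{eq:ed} and \eqref{eq:bounded}.
Now \eqref{eq:test} shows that $R\le C(\delta)$.

In other words, $\sup_{\{r>R\}}\rho\to0$ as $R\to\infty$, uniformly in $n$.
By \eqref{eq:ed}, \eqref{eq:dyadic} and \eqref{eq:bounded}, the same holds for $\int_{\{r>R\}}\rho^2\en$.
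Thus \eqref{eq:upper} gives
\begin{equation}\label{eq:tight}
\int_{\{r>R\}}|\nabla f|^2\to0\quad\text{as }R\to\infty,\text{ uniformly in }n.
\end{equation}

\smallskip
\textit{Step 3. The symbols converge in $L^2$.}
Let $M\ge1$.
In this step, $o(1)$ refers to the limit $n\to\infty$ followed by $M\to\infty$.
Let $\Pi$ be the projection onto the frequencies $|m|>2M$ with respect to rotations about the polar axis.
It acts both on functions and on tensors, and $\Pi f_A=f_{\Pi A}$.
Since the sets $\{r\le R\}$ are invariant under these rotations, Lemma~\ref{lem:basic}\ref{basic:1} gives
\[
\int|\nabla\Pi f|^2\le\frac1{4M^2}\int_{\{r\le R\}}|\nabla\pa_\varphi f|^2+\int_{\{r>R\}}|\nabla f|^2\le\frac{C(R)}{M^2}+\int_{\{r>R\}}|\nabla f|^2.
\]
By \eqref{eq:tight}, the left-hand side is $o(1)$.
As $\la\|u\|_2^4\ge\mu^2\ge1$, Lemma~\ref{lem:quartic} yields
\begin{equation}\label{eq:small}
\langle\mathsf MA,A\rangle=o(1)\quad\text{for }A=\Pi(u_n\otimes u_n).
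\end{equation}

Let $a$ and $b$ be the parts of $u_n$ with $|m|\le M$ and $|m|>4M$, respectively.
The remaining part is $o(1)$ in $L^2$, because $(z_m)\in\ell^2$. Hence
\[
A=a\otimes b+b\otimes a+\Pi(b\otimes b)+o(1).
\]
Each $\Omega_i$ changes the frequency by at most one, so $\mathsf M$ changes the frequency of each factor by at most two.
The three terms are therefore orthogonal with respect to the nonnegative form $\langle\mathsf M\cdot,\cdot\rangle$.
By \eqref{eq:small} and Lemma~\ref{lem:circle},
\[
\|b\|_2\,\|(x\cdot\omega)\,a\|_2=o(1)
\]
for suitable unit vectors $\omega$.

The second factor stays away from zero.
Indeed, $(Y_n^0)^2\lesssim1/\sin\theta$, so the norm of $Y^0_n$ on the band $\{|x\cdot\omega|<t\}$, whose area is $4\pi t$, is $O(t^{1/4})$.
By \eqref{eq:bounded}, for every $t\in(0,1)$,
\[
1\lesssim\kappa(u_n)=|\langle a,Y_n^0\rangle|\le Ct^{1/4}+t^{-1}\|(x\cdot\omega)\,a\|_2,
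\]
and it suffices to fix a small $t$.
We conclude that $\|b\|_2=o(1)$, which means that $g_{u_n}\to g$ in $L^2$.
The mean of $|g_{u_n}|^2$ equals $1$, so Step~1 gives $|g|=1$.

\smallskip
\textit{Step 4. The quantum limit.}
For fixed $m\geq 0$, the Darboux formula \cite[Theorem~8.21.8]{Sz} gives
\[
\sqrt{\sin\theta}\;y_{n,m}(\theta)=\frac1\pi\cos\Big(\Big(n+\frac12\Big)\theta-\frac{m\pi}2-\frac\pi4\Big)+O\Big(\frac1n\Big)
\]
locally uniformly in $(0,\pi)$.
In view of Step~3, it follows that
\[
\sqrt{\sin\theta}\;u_n-\frac1\pi\,\mathrm{Re}\big(g(\varphi)\,e^{i((n+1/2)\theta-\pi/4)}\big)\to0
\]
in $L^2(d\theta\,d\varphi)$, locally away from the poles.
Since $|g|=1$, we obtain \eqref{eq:qlimit} away from the poles.
Both sides of \eqref{eq:qlimit} have total mass one, so no mass goes to the poles.
The limit does not depend on the subsequence, and the theorem is proved.
\qed

\section{Final remarks}\label{sec:remarks}

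\begin{enumerate}
\item Theorem~\ref{thm:shape} applies to the exact minimizers, and to any sequence of counterexamples to \eqref{eq:conj} with $n\to\infty$.
It confines them to small neighborhoods of harmonics with unimodular symbols.
Our estimates do not detect the argument of $g$, which would have to be understood in order to remove the term $C/n$ from \eqref{eq:main}.

\item The constant $C$ in Theorem~\ref{thm:main} is effective, but we have not computed it.
For this reason, the theorem says nothing about small degrees.

\item Section~\ref{sec:flow} uses only local properties of the surface, while the lower bound in Section~\ref{sec:ampl} relies on the rotation group.
We do not know whether a logarithmic term is forced on every surface of positive curvature.

\item In higher dimensions, the divergence of $V$ contains the second elementary symmetric function of the principal curvatures of the level sets.
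This term has no sign, so already Lemma~\ref{lem:identity} would require a different argument.
\end{enumerate}

\end{document}
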